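# THE IRRATIONALITY OF MODULI OF ISOGENIES OF ABELIAN SURFACES

Claude

*Autonomous unpublished manuscript*

For a prime $p$, let $\mathcal S_p=\Gamma_0(p)\backslash\mathbb H_2$ be the moduli space of $(p,p)$-isogenies between principally polarised complex abelian surfaces. It has degree $(p+1)(p^2+1)$ over the moduli space $\mathcal A_1$ of principally polarised surfaces, which is rational. We prove that *every curve through a very general point of $\mathcal S_p$ has gonality at least $cp^3$*, where $c>0$ is an absolute constant. Consequently
$$cp^3\le \operatorname{cov.gon}(\mathcal S_p)\le \operatorname{irr}(\mathcal S_p)\le (p+1)(p^2+1).$$
Here irr is the least degree of a dominant rational map to $\mathbb P^3$, and cov.gon is the least gonality of a covering family of curves.

Sankaran [Sa] showed that the moduli space $\mathcal A_p$ of $(1,p)$-polarised surfaces is of general type for $p\ge173$, and Erdenberger [Er] lowered this to $37$. Such theorems give $\operatorname{cov.gon}\ge2$. How far moduli spaces are from being rational is a question raised by Donagi [BDELU, Problem 4.4]. Polynomial upper bounds appear in [ABL]. Lower bounds that grow with a full level structure come from hyperbolicity ([HTo], [Br]). For modular curves, Abramovich [Ab] showed that gonality is comparable with volume, using the Li–Yau inequality and Selberg's eigenvalue bound. Our theorem is the analogue for $\mathcal S_p$. For $\mathcal A_p$ we deduce the lower bound $cp$, which falls short of the order $p^2$ of its volume.

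Section 1 sets out the strategy and notation. Section 2 proves an expansion theorem for small sets, and Section 3 applies it to plurisubharmonic functions. Section 4 constructs a height function adapted to the cusps. Section 5 bounds the degrees of polar sets. The main theorem is deduced in Section 6.

## 1 Preliminaries.

A moving curve of degree $\eta^2p^3$ yields modular forms of weight $N$ that vanish along it to order about $N/\eta$. We show that a component of the base locus of such forms has degree $O(\eta^{2+\beta}p^3)$ for some $\beta>0$, so $\eta$ cannot be small. To treat gonality we apply this to the graph of a pencil, in the product with $\mathbb P^1$.

Away from the cusps, the gain $\eta^\beta$ comes from the automorphic spectrum. Near the one-dimensional cusps, Eisenstein series destroy it. There we use a second spectral gap, for the Jacobi group.

Throughout, $c$ and $C$ are positive constants independent of $p$.

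Let $G=\mathrm{Sp}(4,\mathbb R)$ and $o=i\mathbf 1_2$, and write $\operatorname{Im}Z=Y=\begin{pmatrix}y_1&y_2\\y_2&y_3\end{pmatrix}$. A point $Z=go$ gives a norm $|v|_Z=|g^{-1}v|$ on $\mathbb R^4$. We use the invariant distance
$$d(go,g'o)=2\log\|g^{-1}g'\|_{\rm op},$$
with balls $B(x,r)$. Each function $\log|v|_Z^2$ is $1$-Lipschitz. In the bounded realisation centred at $x$, the distance from $x$ satisfies $\|W\|_{\rm op}=\tanh(d/2)$.

Put $dd^c=i\partial\bar\partial$ and $\omega=-dd^c\log\det Y$. The function $\rho_x=-\log\det(1-W\bar W)$ satisfies
$$dd^c\rho_x=\omega,\qquad |\partial\rho_x|\le C,\qquad d(x,\cdot)-2\le\rho_x\le2d(x,\cdot).$$
On $\mathbb P^1$, with coordinate $t$, put $\theta=dd^c\log(1+|t|^2)$. A function on $\mathbb H_2$ is *$\eta$-psh* if $dd^cu\ge-\eta\omega$. A function on $\mathbb P^1\times\mathbb H_2$ is *$(\eta,b)$-psh* if $dd^cU\ge-\eta\omega-b\theta$.

We use Hörmander's theorem on $\mathbb C\times\mathbb H_2$ in the following form [Bł]. Let $\Phi$ be psh, and let $\alpha$ be a $\bar\partial$-closed $(0,1)$-form with $i\bar\alpha\wedge\alpha\le H\,dd^c\Phi$. Then $\bar\partial v=\alpha$ has a solution with $\int|v|^2e^{-\Phi}\le\int He^{-\Phi}$.

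The group $\Gamma_0(p)$ is the common stabiliser of the unimodular symplectic lattices
$$\Lambda_1=\mathbb Z^4,\qquad \Lambda_2=p^{-1/2}(\mathbb Z^2\oplus p\mathbb Z^2).$$
Let $\Gamma$ be its extension by the Fricke involution, which exchanges them. We work with $X=\Gamma\backslash\mathbb H_2$ and its invariant probability measure $\mu$. Let $X^\circ$ be the complement of the branch locus, $\bar X$ the Satake compactification and $L$ the ample $\mathbb Q$-line bundle of weight one. Then $L^3\asymp p^3$.

On a rational line $\ell\subset\mathbb R^4$, the primitive vectors of $\Lambda_1$ and $\Lambda_2$ differ by a factor $p^{\pm1/2}$. Let $v_\ell$ be the shorter, and put
$$\mathrm{ht}_\ell=|v_\ell|_Z^{-2},\qquad \mathrm{ht}=\max_\ell\mathrm{ht}_\ell .$$
There are two $\Gamma_0(p)$-orbits of lines, according to which lattice contains $v_\ell$, and one $\Gamma$-orbit. In symplectic coordinates with $v_\ell=e_1$ we have $\mathrm{ht}_\ell=y_1-y_2^2/y_3$, so $dd^c\mathrm{ht}_\ell\le0$.

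Let $\gamma_\ell$ be the largest of the following numbers:

- $\mathrm{ht}_{\ell'}$, for $\ell'\ne\ell$;
- $|\bar v|^{-2}$, for $\bar v\neq0$ in the image of $\Lambda_1\cap\ell^\perp$ or $\Lambda_2\cap\ell^\perp$ in $\ell^\perp/\ell$, with the quotient norm.

The functions $\log\mathrm{ht}$ and $\log\gamma_\ell$ are $1$-Lipschitz.

The stabiliser of $v_\ell$ in $G$ is the Jacobi group $J=\mathrm{SL}(2,\mathbb R)\ltimes\mathrm{Heis}$. It acts transitively on each level set of $\mathrm{ht}_\ell$. If $\mathrm{ht}_\ell(Z)=T$, write $\langle F\rangle_T$ for the average of $F(jZ)$ over $j\in(\Gamma\cap J)\backslash J$.

**Lemma 1.1.** *a) Let $(F_\ell)$ be a $\Gamma$-equivariant family of non-negative functions. Then*
$$\int_X\sum_\ell F_\ell\,d\mu=\kappa\int_0^\infty\langle F_\ell\rangle_T\,\frac{dT}{T^3},\qquad\text{with }\kappa\asymp1 .$$
*b) For $S\ge1$, the proportion of any level set on which $\gamma_\ell\ge S$ is at most $C/S$.*

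*Proof.* The formula in (a) is unfolding. Comparing it with the same formula for $\mathrm{Sp}(\Lambda_1)$ and $\mathrm{Sp}(\Lambda_2)$ shows that $\kappa(1+p^{-2})$ is independent of $p$.

For (b), treat each $\Lambda_i$ separately. Its image in $\ell^\perp/\ell$ is a random unimodular plane lattice. This has a non-zero vector with $|\bar v|^2\le1/S$ with probability at most $\pi/S$. Vectors of $\ell^\perp$ are at least as long as their images.

The remaining lattice vectors lie in the equally spaced affine hyperplanes parallel to $\ell^\perp$, on each of which Heis acts transitively. Their mean number in the ball $|v|^2\le1/S$ is therefore a sum of volumes of non-central slices. This sum is at most the volume $\pi^2/(2S^2)$ of the ball. ∎

## 2 Expansion of small sets.

Let $a_s\in G$ act by $Z\mapsto e^sZ$, and put
$$\sigma_sF(go)=\int_{\mathrm U(2)}F(gka_so)\,dk .$$
The lattices $\Lambda_i$ give two maps $\pi_i:\mathcal S_p\to\mathcal A_1$. Let $\pi_{i*}$ denote averaging over their fibres. All norms use probability measures.

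**Proposition 2.1.** *For $s\ge0$, the norm of $\sigma_s$ on functions of mean zero in $L^2(\mathcal S_p)$ is at most $Ce^{-9s/10}$. For every real $F\in L^2(\mathcal S_p)$,*
$$\langle\sigma_sF,F\rangle\le C_1e^{-s}\|F\|_2^2+C\sum_i\|\pi_{i*}F\|_2^2 ,$$
*where $C_1$ is absolute.*

*Proof.* Write $\pm\nu_1,\pm\nu_2$ for the exponents of the Langlands parameter of a spherical representation of $\mathrm{PGSp}(4,\mathbb R)$. The trivial representation has $\nu=(3/2,1/2)$.

The operator $\sigma_s$ acts by the spherical function $\phi_\nu(a_s)$. We have $|\phi_\nu|\le\phi_{\operatorname{Re}\nu}$, and $\phi_\nu$ is convex and Weyl-invariant in real $\nu$. By [NPP, §3],
$$\phi_\nu(a_s)\le C_\nu e^{(\nu_1-3/2)s}\qquad(\nu_1>\nu_2>0),$$
with an extra factor $1+s$ when $\nu_1=\nu_2>0$. Hence $|\phi_\nu(a_s)|\le C_1e^{-s}$ whenever, after reordering,
$$|\operatorname{Re}\nu_1|\le\tfrac12,\qquad|\operatorname{Re}\nu_2|\le\tfrac12-\tfrac1{17}.\tag{1}$$

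For the discrete spectrum we use Arthur's classification for $\mathrm{SO}(5)$ ([Ar, Theorem 1.5.2], made explicit in [S1], [S2]). There are three cases besides the constants.

- *General and Yoshida types.* The exponents are those of unitary cuspidal representations of $\mathrm{GL}(4)$ or $\mathrm{GL}(2)$. Their real parts are at most $\frac12-\frac1{17}$ in absolute value, by the Luo–Rudnick–Sarnak bound as extended in [MS].
- *Saito–Kurokawa type.* A spherical member has $\nu_1=\frac12$, and $\nu_2$ is the exponent of a Maass cusp form [S2, Table 2]. So (1) holds.
- *Soudry and Howe–Piatetski-Shapiro types.* No member is Iwahori-spherical at every prime [RSY, §2.3]. So these do not occur.

For the continuous spectrum we use Langlands' decomposition [MW]. Series from the Borel subgroup are tempered. Those from the Siegel parabolic have $\operatorname{Re}\nu_2=0$ and $|\operatorname{Re}\nu_1|\le\frac12$. Those from cusp forms on the Klingen Levi have $|\operatorname{Re}\nu_i|\le\frac14$, by Selberg's bound.

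What remains is the space $\mathcal E$ generated by the series $E_i(z)=\sum_{v_\ell\in\Lambda_i}\mathrm{ht}_\ell^{\,z}$ on $\operatorname{Re}z=1$. Here $\operatorname{Re}\nu=(\frac12,\frac12)$. This proves the first assertion.

By the Plancherel formula and Lemma 1.1(a), the projection of $F$ to $\mathcal E$ has squared norm comparable with $\sum_i\int|\langle F,E_i(1+ir)\rangle|^2dr$. The corresponding Eisenstein series of level one pulls back under $\pi_i$ to $E_i+p^{-z}E_{3-i}$. Since $|p^{-z}|\le\frac12$, these two relations have a bounded inverse. The Plancherel formula at level one therefore bounds the squared norm by $C\sum\|\pi_{i*}F\|_2^2$. The projection to the constants satisfies the same bound. ∎

The rate $e^{-s}$ alone would give $\beta=0$. The next lemma improves on it.

**Lemma 2.2.** *For each $K\ge1$ there is $s>0$, depending only on $K$, with the following property. If $q\geq1$, $F\in L^2(X)$ is positive and $\log F$ is $q$-Lipschitz, then $\langle\sigma_sF,F\rangle>Ke^{-qs}\|F\|_2^2$.*

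*Proof.* Take an integer $n\ge4K$, a number $r$ with $e^r>3K$, and $s=nr$. Normalise $\|F\|_2=1$. On $\Gamma\backslash G$ put $F_j(g)=F(ga_{jr}o)$. Suppose that $\int F_0F_n\le Ke^{-qs}$.

The Lipschitz condition gives $F_0F_n\ge e^{-qs}F_j^2$ for $0\le j\le n$. So the numbers $N_j=\int\max(F_0^2,\dots,F_j^2)$ are at most $K$. For some $j\in[1,n]$, invariance of the measure then gives
$$\tfrac14\ge N_j-N_{j-1}=\int\Big(F_0^2-\max_{1\le i\le j}F_i^2\Big)^+ .$$
Thus the set where $F_i\ge F_0/2$ for some $i\in[1,j]$ carries at least $\frac23$ of $\int F_0^2$. On this set $F_n\ge\frac12e^{-q(s-r)}F_0$. Hence $\int F_0F_n\ge\frac13e^re^{-qs}$, a contradiction. ∎

**Theorem 2.3.** *There is an absolute $\alpha>0$ with the following property. Let $E\subset X$ be a measurable set on which $\mathrm{ht}\le S$. If the $R$-neighbourhood $E^R$ has measure at most $\frac12$, then*
$$\mu(E)\le Ce^{-2R}(Se^{-R})^\alpha .$$

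*Proof.* For $r<R$, the function $\sigma_{R-r}1_{E^r}$ vanishes outside $E^R$. As in Tanner's bound for graphs [Ta], Proposition 2.1 then gives
$$\mu(E^r)\le Ce^{-9(R-r)/5}.$$

Take $s$ from Lemma 2.2 with $K=4C_1$. Fix $q\in(1,\frac32]$ with $e^{(q-1)s}\le2$, and put $F=e^{-q\,d(\cdot,E)}$. The preceding bound gives $\|F\|_1\le Ce^{-qR}$. Lemma 2.2 and Proposition 2.1 give
$$\mu(E)\le\|F\|_2^2\le C\sum_i\|\pi_{i*}F\|_2^2 .$$

On $\mathcal A_1$, let $T$ be the inverse squared length of a shortest lattice vector. By reduction theory, each point lies within $\log T+C$ of a fixed base point, and $\{T\ge T_0\}$ has measure $O(T_0^{-2})$.

Since $\log\pi_{i*}F$ is $q$-Lipschitz, we get $\pi_{i*}F\le CT^q\|F\|_1$. We also have $\pi_{i*}F\le(S/T)^q$, because $\mathrm{ht}\le S$ on $E$. Summing over dyadic $T$ gives
$$\|\pi_{i*}F\|_2^2\le C\sum_TT^{-2}\min(Te^{-R},S/T)^{2q}\le Ce^{-2R}(Se^{-R})^{q-1}.$$
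Take $\alpha=q-1$. ∎

## 3 Functions that are almost plurisubharmonic.

In this section $u$ is $\Gamma$-invariant and $\eta$-psh, and $e^u$ is bounded, continuous and not identically zero. Here and below, $\eta$ is smaller than a suitable absolute constant. Put
$$\lambda=\log(1/\eta),\qquad S=\eta^{-11/12}.$$

**Lemma 3.1.** *Let $\int$ denote either the average over $X$ or any of the averages $\langle\,\cdot\,\rangle_T$. Put $m=\log\int e^u$. Then, for some $n\asymp1/\eta$,*
$$\int e^{n(u-m)}\le\eta^{-C},\qquad\int|e^{u-m}-1|\le C\eta\lambda .$$

*Proof.* In both cases there is an operator $\sigma$ that averages over circles of fixed radius in holomorphic geodesic discs, and has norm at most $1-c$ on functions of mean zero. On $X$, take $\sigma_s$ with $s$ large.

On a level set, use the right action of $\mathrm{SL}(2,\mathbb R)$ on $(\Gamma\cap J)\backslash J$. This moves the entry $\tau$ of $\operatorname{diag}(iT,\tau)$. The functions of mean zero split into three parts.

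- On Heis-invariant functions, Selberg's bound applies.
- The other functions fixed by the centre of Heis form a tempered representation of $\mathrm{SL}(2,\mathbb R)$ [HT, Chapter V].
- For a non-trivial central character, the representation is the oscillator representation tensored with a unitary one. It therefore has a dense set of matrix coefficients in $L^{4+\varepsilon}$.

By [CHH] the gap is uniform.

We now use the moment-doubling argument of [AS]. Put $m_k=k^{-1}\log\int e^{ku}$ and $g=e^{ku/2}$. The sub-mean inequality and Jensen's inequality give $\sigma g\ge e^{-Ck\eta}g$. Pairing with $g$ gives
$$\int g^2-\Big(\int g\Big)^2\le Ck\eta\int g^2 .$$
So $m_k-m_{k/2}\le C\eta$ for $k\le c/\eta$. Let $n$ be the largest power of $2$ in this range. Then $m_n-m\le C\eta\lambda$, which is the first claim.

Since $x^{1/n}\le1+x/n$, it follows that $\int(e^{u-m}-1)^+\le C\eta\lambda$. As $e^{u-m}-1$ has mean zero, this proves the second claim. ∎

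For the rest of the section, $m=\log\int_Xe^u\,d\mu$.

**Proposition 3.2.** *There is an absolute $\beta\in(0,\frac12]$ such that*
$$\mu\{\mathrm{ht}\le S,\ |u-m|>1\}\le\eta^{2+\beta}.$$

*Proof.* Define $R$ by $e^{-R}=\eta\lambda^5$. Let $N$ be the set of $x$ such that $u$ exceeds $m+\eta\lambda^2$ somewhere in $B(x,R+5)$.

The supremum of $e^{n(u-m)}$ on that ball is at most $C$ times its integral over $B(x,R+6)$. By Lemma 3.1, the mean of this integral over $x$ is at most $\eta^{-C}$. Hence $\mu(N)\le\eta^{-C}e^{-c\lambda^2}\le\eta^3$.

Let $E$ be the set of $x\notin N$ with $\mathrm{ht}(x)\le3S$ and $u\le m-\lambda^{-2}$ on $B(x,1)$. For $x\in E$, consider the psh function
$$u-m-\eta\lambda^2+\eta(\rho_x-2R-10).$$
It is at most $0$ on $B(x,R+5)$, and at most $-\lambda^{-2}$ on $B(x,1)$. Apply the three-circles theorem on complex lines through the origin of the bounded realisation. It shows that the function is at most $-c\lambda^{-2}e^{-R}=-c\eta\lambda^3$ on $B(x,R)$.

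Thus $u\le m-\eta\lambda^2$ on $E^R$, and Lemma 3.1 gives $\mu(E^R)\le\frac12$. By Theorem 2.3,
$$\mu(E)\le\lambda^C\eta^{2+\alpha/12}.$$

Finally, let $x\notin N\cup E$ have $\mathrm{ht}(x)\le3S$. The function $\lambda^2(u-m)$ is $1$-psh, is at most $1$ on $B(x,5)$, and exceeds $-1$ somewhere in $B(x,1)$. Uniform exponential integrability [Hö, Theorem 4.4.5] gives $\int_{B(x,1)}e^{-c\lambda^2(u-m)}\le C$. So $|u-m|>1$ on a proportion at most $\eta^3$ of this ball. Averaging over $x$ proves the result. ∎

**Proposition 3.3.** *Put $\Theta(T)=\log\langle e^u\rangle_T-\eta\log T$. There is an absolute $T_*\ge10$ such that $|\Theta(T_*)-m|\le C\eta\lambda$, and such that on $[T_*,\infty)$ the function $\Theta$ is convex with slopes in $[-C\eta\lambda,0]$.*

*Proof.* An average of functions with psh logarithms has a psh logarithm. Apply this to the functions $e^{u(jZ)}(\det Y)^{-\eta}$, and restrict to $Z=\operatorname{diag}(\zeta,i)$. This shows that $\Theta(\operatorname{Im}\zeta)$ is subharmonic, so $\Theta$ is convex. It is bounded above at infinity, so it is non-increasing.

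By Lemma 1.1(b), choose $T_*$ so that $\gamma_\ell<T_*/4$ on at least half of every level set. The regions $\{\gamma_\ell<T_*/4\le\mathrm{ht}_\ell\le T_*\}$ are disjoint. Apply Lemma 1.1(a) to them, together with both cases of Lemma 3.1. We obtain
$$\int_{T_*/4}^{T_*}\min(1,|\Theta(T)-m|)\,dT\le C\eta\lambda .$$
Hence $|\Theta-m|\le C\eta\lambda$ at some point of $[T_*/4,T_*/2]$ and at some point of $[3T_*/4,T_*]$. Convexity gives both assertions. ∎

## 4 A height function at the boundary.

We want to compose $\Theta$ with a $\Gamma$-invariant height. The function $\mathrm{ht}$ is unsuitable, because it has corners of the wrong sign near the zero-dimensional cusps. There we replace it by the piecewise linear function that defines Igusa's compactification [Ig].

**Proposition 4.1.** *There are continuous functions $\mathbf T:X\to[T_*,\infty)$ and $\vartheta:(0,\infty)\to[T_*,\infty)$ with the following properties.*

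*a) $dd^c\mathbf T\le CS\omega$ and $dd^c\vartheta(\mathrm{ht}_\ell)\le CS\omega$.*

*b) $|\vartheta(T)-T|\le CS$, and $\vartheta(T)=T_*$ for $T\le S$.*

*c) $\mathbf T=T_*$ where $\mathrm{ht}\le S$, and $\mathbf T=\vartheta(\mathrm{ht}_\ell)$ where $\gamma_\ell<S$.*

*Proof.* First consider a single lattice $\Lambda_i$. Let $v$ be a shortest vector and $T=|v|^{-2}$. Let $h$ be the inverse squared minimum of the plane lattice in $v^\perp/\mathbb Rv$. We work on the set $T>10S$.

Any two lattice vectors of length less than $1$ are symplectically orthogonal. So $v$ is unique up to sign unless $h\ge T$.

Where $h>S$, the vectors of length less than $1$ span a locally constant Lagrangian sublattice. Choose a symplectic basis starting with a reduced basis $v,v'$ of it. Then $h=y_3\le\frac43T$ and $|y_2|\le y_3/2$. Put
$$\varsigma=\min_N\operatorname{tr}(NY),$$
where $N$ runs over the positive definite integral symmetric matrices. This is independent of the basis and is a minimum of pluriharmonic functions. Since $Y\ge\operatorname{diag}(T,0)$, we have
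$$T\le\varsigma\le y_1+y_3\le T+\tfrac54h\le3T .$$

Fix a smooth function $\zeta\geq0$ equal to $0$ on $[0,\frac32]$ and to $1$ on $[\frac52,\infty)$. Define
$$H=\begin{cases}T&h\le S,\\ \min\big(T+8S\zeta(h/S),\,\varsigma\big)&S<h<3S,\\ \varsigma&h\ge3S.\end{cases}$$
The formulas agree near $h=S$ and near $h=3S$. Locally, $H$ is a minimum of smooth functions $g$ with $dd^cg\le CS\omega$ and $|\partial g|\le Cg$.

Fix a smooth convex function $\chi_1$ that is $0$ on $[0,40]$ and equals $x-50$ for $x\ge60$. Put $\chi(x)=S\chi_1(x/S)$. Then $H_i=\chi(H)$ extends by zero to $\mathbb H_2$, and $dd^cH_i\le CS\omega$. Where $\gamma_\ell<S$ we have
$$H_1+H_2=\chi(\mathrm{ht}_\ell)+\chi(\mathrm{ht}_\ell/p).$$

Let $\phi$ be the inverse of the function $x\mapsto x+\chi(x/p)$. It is concave, with slopes in $(0,1]$. Set
$$\mathbf T=T_*+\phi(H_1+H_2),\qquad\vartheta(T)=T_*+\phi\big(\chi(T)+\chi(T/p)\big).$$
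These functions have the stated properties. ∎

## 5 Degrees of polar sets.

Fix a large even integer $w$, independent of $p$, and let $b\ge1$ be an integer. For a continuous function $h$ on $\mathbb P^1\times\mathbb H_2$, let $\mathcal H(h)$ be the space of holomorphic functions $F$ on $\mathbb C\times\mathbb H_2$ for which
$$|F|_h^2=|F|^2e^{-2h}(1+|t|^2)^{-3b-2}(\det Y)^w$$
is integrable. The measure is Lebesgue measure times invariant volume.

The Bergman density is $B_h(z)=\sup_{\|F\|=1}|F|_h^2(z)$. Clearly
$$h\le h'\text{ and }h(z)=h'(z)\quad\Longrightarrow\quad B_h(z)\le B_{h'}(z).\tag2$$

Let $\Gamma'$ be the intersection of $\Gamma_0(p)$ with the principal congruence subgroup of level $3$, and put $X'=\Gamma'\backslash\mathbb H_2$. If $h$ is $\Gamma$-invariant, the integral of $B_h$ over $\mathbb C\times X'$ is the von Neumann $\Gamma'$-dimension of $\mathcal H(h)$ [At]. This dimension is unchanged on passing to an equivalent invariant norm. So for every *bounded* invariant $h$,
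$$\int_{\mathbb C\times X}B_h\,dt\,d\mu=D,\qquad\text{where } D=c_w(3b+1).\tag3$$

**Lemma 5.1.** *Let $h$ and $h'$ be continuous and $(1,b)$-psh. If they agree on $\mathbb P^1\times B(x,R)$, with $R\ge5$, then $B_{h'}\ge(1-Ce^{-36R})B_h$ on $\mathbb C\times\{x\}$.*

*Proof.* This is a standard localisation argument (compare [De]). Let $F\in\mathcal H(h)$ be a unit extremal function at $(t,x)$.

In each use of Hörmander's theorem we add to the weight a non-positive $C$-psh function. It is supported in $\{\rho_x\le1\}$ and equals $3\log\rho_x+O(1)$ near $x$. This forces solutions to vanish on $\mathbb C\times\{x\}$.

Put $\rho_j=j(1-e^{-\rho_x/j})$ and $I_j=\int|F|_h^2e^{72\rho_j}$. Let $g$ be $e^{72\rho_j}$ multiplied by a cut-off that is $0$ for $\rho_x\le1$ and $1$ for $\rho_x\ge2$. For $w$ large, we can solve $\bar\partial v=F\bar\partial g$ with
$$\int|v|_h^2e^{-72\rho_j}\le CI_j/w\le I_j/4 .$$
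The holomorphic function $gF-v$ vanishes at $(t,x)$, so it is orthogonal to $F$. Hence $\int g|F|^2_h\le I_j/2$. This gives $I_j\le C$, and in the limit $\int|F|_h^2e^{72\rho_x}\le C$.

Now cut $F$ off between $\rho_x=R-3$ and $\rho_x=R-2$, and correct it by Hörmander's theorem for $h'$. The result has the same value at $(t,x)$, and its norm in $\mathcal H(h')$ is at most $1+Ce^{-36R}$. ∎

**Lemma 5.2.** *Let $h=h(t,\mathrm{ht}_\ell)$ and $h_0=h_0(t)$ be bounded. Suppose that $h\le h_0$, with equality where $\mathrm{ht}_\ell\le S_0$. Then $B_h$ depends only on $t$ and $T=\mathrm{ht}_\ell$, and*
$$\int_{S_0}^\infty\!\!\int_{\mathbb C}B_h\,dt\,\frac{dT}{T^3}\ge\frac D{2S_0^2}.$$

*Proof.* Take $v_\ell=e_1$, so that $\det Y=Ty_3$. Take Fourier transforms in the top left entry of $Z$. This decomposes $\mathcal H(h)$ as a direct integral over $\xi>0$ of tensor products.

The first factor is a space of functions of the other two entries. It does not depend on $h$, and by $J$-invariance it has constant Bergman density $c(\xi)$. The second factor is the space of polynomials in $t$ of degree at most $3b$, with weight $\int_0^\infty W_{h,\xi}\,dT$, where
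$$W_{h,\xi}(t,T)=e^{-2h(t,T)-\xi T}\,T^{w-3}(1+|t|^2)^{-3b-2}.$$
Let $K_{h,\xi}(t)$ be its reproducing kernel on the diagonal. Then
$$T^{-3}B_h=\int_0^\infty c(\xi)K_{h,\xi}(t)W_{h,\xi}(t,T)\,d\xi .$$

For each $\xi$, the integral of $K_{h,\xi}W_{h,\xi}$ over all $(t,T)$ is $3b+1$. Since $K_{h,\xi}\le K_{h_0,\xi}$, the part with $T\le S_0$ is no larger for $h$ than for $h_0$. The part with $T>S_0$ is therefore no smaller. For $h_0$ the claimed inequality is an equality, by (3). ∎

Let $U$ be a $\Gamma$-invariant function on $\mathbb P^1\times\mathbb H_2$ such that $e^U$ is bounded and continuous. Assume that the zero set of $e^U$ in $\mathbb P^1\times X$ is algebraic and contains no fibre $\{t\}\times X$.

Call a component $V$ of this zero set a *pole* of $U$ if it meets $\mathbb C\times X^\circ$ and $e^{U(z)}=O(|z-z_0|^8)$ at general points $z_0\in V$. Poles of a function $u$ on $X$ are defined in the same way.

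**Theorem 5.3.** *If $U$ is $(\eta,b)$-psh and $V$ is a pole of dimension $k\geq 1$, then*
$$L^k\cdot V\le C\eta^{2+\beta}\,b\,p^3 .$$
*A pole of an $\eta$-psh function on $X$ satisfies the same bound with $b=1$.*

*Proof.* The second statement follows from the first, applied to $e^U=e^u+|t|^8/(1+|t|^2)^4$.

*Step 1: a regular approximation to $U$.* Let $\Theta(t,T)$ be the function of Proposition 3.3 for $u=U(t,\cdot)$. It is continuous. The averaging argument used there shows that $\Theta(t,\operatorname{Im}\zeta)+b\log(1+|t|^2)$ is psh.

For $T\ge T_*$, Legendre duality gives
$$\Theta(t,T)=\sup_{0\le\xi\le C\eta\lambda}\big(\Theta^*(t,\xi)-\xi T\big),\qquad \Theta^*(t,\xi)=\inf_{T>T_*}\big(\Theta(t,T)+\xi T\big).$$
By Kiselman's minimum principle [Ki], each $\Theta^*(\cdot,\xi)$ either satisfies $dd^c\ge-b\theta$ or is identically $-\infty$.

Since $\eta\lambda S$ is small, Proposition 4.1(a) shows that the following functions are $(1,b)$-psh, for $n\geq T_*$:
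$$\varphi=U-\eta\log\mathbf T,\qquad f=\Theta(t,\mathbf T),\qquad f_n=\Theta(t,\min(\mathbf T,n)),$$
$$h_0=\Theta(t,T_*),\qquad h_{n,\ell}=\Theta\big(t,\min(\vartheta(\mathrm{ht}_\ell),n)\big).$$
The last three are bounded, and the first two are bounded above.

Put $S_0=\eta^{-5/6}$, and define
$$\mathcal G_0=\{\mathrm{ht}<S_0,\ |\varphi-f|\le2\},\qquad\mathcal G_\ell=\{\gamma_\ell<S_0\le\mathrm{ht}_\ell,\ |\varphi-f|\le2\}.$$
These sets are disjoint. Let $\mathcal G\subset\mathbb C\times X$ be the image of their union.

Fix $t$. By Propositions 3.2 and 3.3 and Lemma 1.1(a), the slice of $\mathcal G_0$ has measure at least
$$1-\frac{\kappa}{2S_0^2}-\eta^{2+\beta}.$$

Now suppose that $\gamma_\ell<S_0\le T=\mathrm{ht}_\ell$. Propositions 3.3 and 4.1 give
$$\varphi-f=U-\log\langle e^U\rangle_T+O(\eta\lambda S).$$
By Lemmas 3.1 and 1.1(b), $\mathcal G_\ell$ therefore contains a proportion at least $1-C/S_0$ of each level set with $T\ge S_0$.

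*Step 2: almost all of the Bergman mass lies in $\mathcal G$.* Let $R=\log(S/S_0)=\lambda/12$. By Proposition 4.1(c), $f_n=h_0$ over the $R$-ball about any point of $\mathcal G_0$. Likewise $f_n=h_{n,\ell}$ over the $R$-ball about any point of $\mathcal G_\ell$. Lemmas 5.1, 5.2 and 1.1(a) give
$$\int_{\mathcal G}B_{f_n}\ge(1-C\eta^3)\,D\left[1-\frac\kappa{2S_0^2}-\eta^{2+\beta}+\Big(1-\frac C{S_0}\Big)\frac\kappa{2S_0^2}\right].$$
Since $S_0^{-3}=\eta^{5/2}$, this is at least $(1-C\eta^{2+\beta})D$.

Put $g_n=\max(f_n,\varphi-2)$ and $g=\max(f,\varphi-2)$. On $\mathcal G$ we have $g_n=f_n$, so $B_{g_n}\ge B_{f_n}$ there by (2). As $g_n$ is bounded, (3) shows that $B_{g_n}$ has mass at most $C\eta^{2+\beta}D$ outside $\mathcal G$.

By (2) again, $B_g\le B_{g_n}$ where $\mathbf T\le n$. Letting $n\to\infty$ gives
$$\int_{\mathcal G^c}B_g\,dt\,d\mu\le C\eta^{2+\beta}b.\tag4$$

*Step 3: interpolation.* Fix a weight $w_0$ in which the forms of level one have no common zero on the Satake compactification. Choose $k$ general forms $F_1,\dots,F_k$ of this weight.

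By Bertini's theorem, they cut the preimage of $V$ in $\mathbb C\times X'$ in
$$P=w_0^k\,(L^k\cdot V)\deg(X'/X)$$
distinct general points. Let $\Sigma$ be the preimage of these points in $\mathbb C\times\mathbb H_2$. Let $\mathcal Q\subset\mathcal H(g)$ be the orthogonal complement of the functions vanishing on $\Sigma$.

Write $\|F_j\|$ for the pointwise Petersson norm. For a suitable absolute $C$, the function
$$\psi=\log\Big(e^U+\sum\|F_j\|^8\Big)-C\rho_o$$
is bounded above. It is $(C',b)$-psh with $C'$ absolute. At each point of $\Sigma$, $e^{-\psi}$ has an isolated non-integrable singularity.

Hörmander's theorem, with $\psi$ added to the weight, thus gives an element of $\mathcal H(g)$ equal to $1$ at any chosen point of $\Sigma$ and to $0$ at the others. The evaluation map $\mathcal Q\to\ell^2(\Sigma)$ is bounded, because $g$ is bounded above. It is equivariant and has dense image. Therefore $\dim_{\Gamma'}\mathcal Q\ge P$.

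*Step 4: a trace estimate.* Let $F\in\mathcal Q$. Let $\chi$ be a cut-off equal to $1$ on $(-\infty,-3]$ and to $0$ on $[-2,\infty)$.

Solve $\bar\partial v=F\,\bar\partial\chi(\varphi-f)$, with $2g$ replaced in the weight by
$$\Phi=\varphi+\log(e^\varphi+e^f).$$
We have $\Phi\le2g+C$ everywhere. On $\{-3\le\varphi-f\le-2\}$ we also have $\Phi\ge2g-C$, and the Levi form of the total weight dominates $c\,i\partial(\varphi-f)\wedge\bar\partial(\varphi-f)$. Hence the holomorphic function $\tilde F=\chi(\varphi-f)F-v$ satisfies
$$\int|\tilde F|_g^2\le C\int_{\mathcal G^c}|F|_g^2 .$$

Since $e^{-\Phi}$ is not integrable at the points of $\Sigma$, we have $\tilde F=F$ on $\Sigma$. Among functions with these values, $F$ has the least norm. So every $F\in\mathcal Q$ satisfies $\|F\|^2\le C\int_{\mathcal G^c}|F|_g^2$.

Take $\Gamma'$-traces, in the manner of Landau [La], and use (4). We obtain
$$P\le\dim_{\Gamma'}\mathcal Q\le C\eta^{2+\beta}b\operatorname{Vol}(X').$$
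Since $\operatorname{Vol}(X')\asymp p^3\deg(X'/X)$, the theorem follows. ∎

## 6 Conclusions.

A *covering family* on a projective variety $W$ is an irreducible closed subset $\mathcal V\subset B\times W$ that dominates both factors. We require its general fibre $V_s$ to be irreducible, with $0<\dim V_s<\dim W$.

Let $(W,M)$ be either $(\bar X,L)$ or $(\mathbb P^1\times\bar X,\ L+a\,\mathcal O_{\mathbb P^1}(1))$, with $a>0$ rational. The next lemma uses the gap and differentiation argument of Ein, Küchle and Lazarsfeld [EKL].

**Lemma 6.1.** *Let $n=\dim W$. Suppose that a covering family of $k$-dimensional subvarieties satisfies*
$$\eta^{n-k}M^n\ge10^5\,M^k\cdot V_s .$$
*Then a general $V_s$ lies in a member $V'$ of a covering family, such that $V'$ is a pole of an $\eta$-psh function (in the first case) or of an $(\eta,\eta a)$-psh function (in the second).*

*Proof.* Let $N$ be large and divisible, and put $\nu=\lceil4N/\eta\rceil$. The cuspidal sections of $NM$ form a space of dimension asymptotic to $N^nM^n/n!$.

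Through a general $s$, choose an $(n-k)$-dimensional subfamily that is generically finite over $W$, and resolve its total space. The fibre over $s$ has trivial normal bundle. So vanishing to order greater than $3\nu$ along $V_s$ imposes at most
$$(1+o(1))\,(3\nu)^{n-k}N^k(M^k\cdot V_s)$$
conditions.

After shrinking $B$, we obtain an algebraic family $F(s,\cdot)$ of non-zero cuspidal sections with this vanishing. We may also assume that $B$ has étale coordinates $s$. By [EKL, Lemma 2.1], multiplicity along a subvariety that dominates one factor can be computed on a general fibre over that factor. So $F$ has multiplicity greater than $3\nu$ along $\mathcal V$.

Work over the smooth locus of $W$. Let $\Sigma_j$ be the common zero set of the derivatives $\partial_s^IF$ with $|I|\le j\nu$. Choose components $\mathcal V_j$ of $\Sigma_j$ with
$$\mathcal V\subset\mathcal V_3\subset\mathcal V_2\subset\mathcal V_1\subset\mathcal V_0 .$$
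Their codimensions lie between $1$ and $3$, so $\mathcal V_j=\mathcal V_{j+1}$ for some $j$.

This variety dominates $W$. By the same lemma of [EKL], $F$ has multiplicity greater than $(j+1)\nu$ along it. The sections defining $\Sigma_j$ therefore vanish along it to order at least $\nu$.

For general $s$, let $V'$ be a component of $(\mathcal V_j)_s$ containing $V_s$. After a finite base change, these components form a covering family. Put
$$U=\frac4\nu\log\sum_{|I|\le j\nu}\|\partial_s^IF(s,\cdot)\|^2 ,$$
using the Petersson and Fubini–Study metrics, and first removing any common factor that depends only on $t$. Cusp forms have bounded Petersson norm, so $U$ has the required properties. ∎

**Proposition 6.2.** *Every covering family on $\bar X$ satisfies $L^k\cdot V_s\ge cp^3$.*

*Proof.* Choose a covering family of least degree $\delta$, and put $\eta^2=10^5\delta/L^3$. Suppose that $\eta$ is small. Lemma 6.1 and Theorem 5.3 give a covering family of degree at most $C\eta^{2+\beta}p^3\le C\eta^\beta\delta<\delta$. This is impossible, so $\eta\ge c$. ∎

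**Theorem 6.3.** *There is an absolute constant $c>0$ such that, for every prime $p$, every curve through a very general point of $\mathcal S_p$ has gonality at least $cp^3$. In particular,*
$$cp^3\le\operatorname{cov.gon}(\mathcal S_p)\le\operatorname{irr}(\mathcal S_p)\le(p+1)(p^2+1).$$

*Proof.* The upper bound comes from the map $\mathcal S_p\to\mathcal A_1$. Gonality does not increase on passing to the image of a curve, so it suffices to prove the lower bound on $X$.

Curves on $\bar X$ equipped with a pencil form countably many families. A curve of gonality $r$ through a very general point therefore belongs to a family of curves, with pencils of degree $r$, that dominates $X$. Let $\delta$ be their $L$-degree. By Proposition 6.2, $\delta\ge cp^3$.

The graphs of the pencils and their translates by $\mathrm{PGL}(2)$ form a covering family of curves $V_s$ on $\mathbb P^1\times\bar X$. Put
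$$a=\delta/r,\qquad\eta^3=10^5\,r/L^3 .$$
Then $M^4=4aL^3$ and $M\cdot V_s=2\delta$, so Lemma 6.1 applies. It gives a function $U$ with a pole $V'\supset V_s$. Suppose that $\eta$ is small.

If $\dim V'\ge2$, take a component of the fibre of $V'$ over a general $t$. It is a pole of $U(t,\cdot)$, and it moves in a covering family on $\bar X$. By Theorem 5.3 its degree is at most $C\eta^{2+\beta}p^3$. This contradicts Proposition 6.2.

So $V'=V_s$. Theorem 5.3, with $b=\lceil\eta a\rceil$, gives
$$\delta\le C\eta^{2+\beta}\Big(\frac{\eta\delta}r+1\Big)p^3\le C\eta^\beta\delta ,$$
again a contradiction. Hence $\eta\ge c$, which means that $r\ge cp^3$. ∎

*Remarks.* a) The theorem is a sharp isogeny bound over function fields. Consider a non-isotrivial family of principally polarised abelian surfaces over a curve of gonality $r$, with one fibre very general. If the family admits a $(p,p)$-isogeny over the function field of the curve, then $p\le Cr^{1/3}$. Pulling back rational curves from $\mathcal A_1$ shows that the exponent cannot be lowered.

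b) Every positive-dimensional subvariety through a very general point of $\mathcal S_p$ also has covering gonality at least $cp^3$.

**Corollary 6.4.** *The moduli space $\mathcal A_p$ of $(1,p)$-polarised abelian surfaces has covering gonality at least $cp$.*

*Proof.* The threefold of Iwahori level $p$ is finite over $\mathcal S_p$ and has degree $(p+1)^2$ over $\mathcal A_p$. A covering family of gonality $r$ on $\mathcal A_p$ thus gives one of gonality at most $(p+1)^2r$ on $\mathcal S_p$. ∎

I expect the true order for $\mathcal A_p$ to be $p^2$, but have not proved this. The obstacle is Proposition 4.1. It uses the fact that short vectors of a unimodular symplectic lattice are orthogonal, and this fails for a lattice of type $(1,p)$ rescaled to covolume one.
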